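\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\PGL}{PGL}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\NN}{\mathbf N}
\newcommand{\RR}{\mathbf R}
\newcommand{\FF}{\mathscr F}
\newcommand{\TT}{\mathscr T}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title{Orbit closures of wall trees in $\tilde A_2$-buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a cocompact lattice of a building of type $\tilde A_2$, Bruhat--Tits or exotic. We prove that every wall tree is either periodic or equidistributed modulo $\Gamma$, and we classify the closed $\Gamma$-invariant sets of pairs of chambers at infinity at distance two.
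\end{abstract}

\tableofcontents

\section*{Introduction}

Ratner's theorems describe the closure of every orbit of a group generated by unipotent elements on a quotient $\Gamma\backslash G$. They hold for real and $p$-adic Lie groups \cite{Ratner91,Ratner95,MT}. Their extension to local fields of positive characteristic is an old problem. Results are available for horospherical groups and their joinings \cite{Moh,EM}, for measures invariant under semisimple groups \cite{EG,MSG}, and for measures of positive entropy under diagonal groups \cite{ELM}. In \cite{MSG}, Mohammadi and Salehi Golsefidy also study solvable groups $SU$, where a torus $S$ normalizes a unipotent group $U$. They ask for a classification of the orbit closures of such groups. Their theorem does not give one, because it applies to invariant measures which are ergodic for $U$ alone.

For $G=\PGL_3(K)$ these questions can be read in the Bruhat--Tits building, and they then make sense for any building of type $\tilde A_2$. Many such buildings are \emph{exotic}, meaning that they come from no algebraic group, and yet admit cocompact lattices; see \cite{Ronan,BCL}. These lattices are not linear \cite{BCL}, and the whole automorphism group is often discrete \cite{Radu}. There is thus no unipotent flow to work with.

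A good deal of ergodic theory nevertheless survives. The boundary of the building is a projective plane. An \emph{antiflag} of this plane, that is, a point $p$ and a line $L$ with $p\notin L$, spans a convex subset $W(p,L)$ of the building. It is the product of a tree with $\RR$ and is called a \emph{wall tree}. Bader, Caprace and L\'ecureux proved that the singular Cartan flow, whose underlying space consists of marked wall trees, is ergodic \cite{BCL}. L\'ecureux and Witzel extended this to all two-dimensional affine buildings \cite{LW}. Bader, Furman and L\'ecureux showed that every pair of distinct points of the plane has a dense orbit \cite{BFL}. Ergodicity says that almost every wall tree is dense modulo the lattice, but it says nothing about a given one. For trees, Ratner-type theorems without an algebraic group are due to Ciobotaru, Finkelshtein and Sert \cite{CFS}. We know of none for exotic buildings.

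In this paper we solve the orbit closure problem for wall trees. By a \emph{cocompact lattice} we mean a group $\Gamma$ acting properly and cocompactly on a locally finite building. We assume that it does not exchange points and lines, which is always true of a subgroup of index at most two. An antiflag is \emph{periodic} if its stabilizer in $\Gamma$ is cocompact on its wall tree. Let $\TT$ be the space of triples $(\xi,L,p)$, where $(p,L)$ is an antiflag and $\xi$ is a point of $L$. Such a triple amounts to the pair of chambers $(\xi,L)$ and $(p,\xi p)$, which are at gallery distance two.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a cocompact lattice of a building of type $\tilde A_2$. Then every antiflag is periodic or has a dense $\Gamma$-orbit. More precisely, let $Y\subsetneq\TT$ be closed and $\Gamma$-invariant. Then there are finitely many orbits of periodic antiflags such that $Y$ is the set of all triples $(\xi,L,p)$ with $(p,L)$ in one of these orbits.
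\end{theorem}

For Bruhat--Tits buildings the theorem reads as follows. To our knowledge this is new in positive characteristic, where it answers the question of \cite{MSG} for the full diagonal torus and a root group of $\PGL_3$.

\begin{corollary}
Let $K$ be a non-archimedean local field of any characteristic, and let $\Gamma$ be a cocompact lattice in $G=\PGL_3(K)$. Let $A$ be the diagonal group, $U$ the root group of the entry $(1,2)$, and $H\supset AU$ the group of block diagonal matrices with blocks of sizes $2$ and $1$. Then every closed $AU$-invariant proper subset of $\Gamma\backslash G$ is a finite union of compact $H$-orbits. In particular every $H$-orbit is compact or dense.
\end{corollary}

\begin{proof}
We have $G/AU=\TT$, and $G/H$ is the space of antiflags. Closed $AU$-invariant subsets of $\Gamma\backslash G$ correspond to closed $\Gamma$-invariant subsets of $G/AU$. The group $gHg^{-1}$ acts properly and cocompactly on the wall tree of $gH$. So this antiflag is periodic exactly when the $H$-orbit of $\Gamma g$ is compact, and Theorem \ref{thm:main} applies.
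\end{proof}

Theorem \ref{thm:main} comes from an equidistribution statement in the space $\FF$ of parametrized apartments, or \emph{flats}. Precise definitions are in Section \ref{sec:flats}. A flat $\phi$ has a triangle $(p_1,p_2,p_3)$ at infinity, and lies in the wall tree of its antiflag $(p_3,p_1p_2)$. The translation group $\Lambda=\ZZ e_1+\ZZ e_2$ of the model apartment acts on $\FF$ by maps $\tau_v$. Moving $p_2$ at random along the line $p_1p_2$ gives a probability measure $\lambda_\phi$, which replaces a piece of $U$-orbit. The compact space $\Gamma\backslash\FF$ carries the prouniform probability measure $\mu_0$, of full support. Each orbit $\OO$ of periodic antiflags defines another probability measure $\mu_\OO$.

\begin{theorem}\label{thm:equi}
For a flat $\phi$, let $\mu_{\phi,N}$ be the image in $\Gamma\backslash\FF$ of
\[
\frac1{N^2}\sum_{0\le s,t<N}(\tau_{se_2-te_1})_*\lambda_\phi .
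\]
\begin{enumerate}
\item If the antiflag of $\phi$ is not periodic, then $\mu_{\phi,N}\to\mu_0$ in the weak-* topology. If it belongs to a periodic orbit $\OO$, then $\mu_{\phi,N}\to\mu_\OO$.
\item If $(\OO_r)$ is a sequence of pairwise distinct periodic orbits, then $\mu_{\OO_r}\to\mu_0$.
\end{enumerate}
\end{theorem}

The second part is the counterpart of the theorem of Mozes and Shah \cite{MozesShah}. The general plan of the proof is the one used by Eskin, Mirzakhani and Mohammadi for translation surfaces \cite{EMM}. One classifies the measures invariant under a solvable group, and then shows that orbits do not accumulate on the exceptional ones. Call a measure \emph{horocyclic} if it is an average of measures $\lambda_\phi$. The first step is the following.

\begin{theorem}\label{thm:measures}
Every $\Lambda$-invariant horocyclic probability measure on $\Gamma\backslash\FF$ is a countable convex combination of $\mu_0$ and of measures $\mu_\OO$.
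\end{theorem}

To prove it we adapt the high entropy method of Einsiedler and Katok \cite{EK}, together with the comparison of the entropies of a map and of its inverse used in \cite{MT}. The product structure of leafwise measures becomes an identity between convex hulls in an apartment. The commutator of two root groups is replaced by a perspectivity between two lines. No algebraic identity is needed, which is why neither Desargues' theorem nor the characteristic plays a role. The remaining ingredient is the shape of the intersection of two wall trees. We use it twice: to show that measures without transverse entropy are periodic, and to keep a wall tree away from the periodic ones. The second use is a discrete form of the height function method of Eskin, Margulis and Mozes \cite{EMaMo}.

Invariance under the whole group $\Lambda$ is essential to our argument. We do not classify horocyclic measures which are invariant under a smaller group of translations, we obtain no rate of convergence, and we do not treat the types $\tilde C_2$ and $\tilde G_2$.

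\medskip
\textbf{Structure of the paper.} Section \ref{sec:flats} translates between flats and triangles at infinity, and introduces the measures. Section \ref{sec:entropy} contains the entropy argument. Section \ref{sec:pairs} studies pairs of wall trees. The three theorems are deduced in Section \ref{sec:conclusion}, which is followed by a list of notations.

\section{Flats and triangles at infinity}\label{sec:flats}

\subsection{Generalities}

Throughout, $X$ is a thick locally finite building of type $\tilde A_2$, with its complete system of apartments and vertex set $X^0$. Each edge lies in $q+1\geq3$ alcoves. We fix a cocompact lattice $\Gamma$. In the projective plane at infinity, $ab$ denotes the line through two distinct points $a$ and $b$.

Fix a vertex $x$. For a point or a line $a$ at infinity, let $a[n]$ be the vertex at distance $n$ from $x$ on the ray $[x,a)$. We call $\bar a=a[1]$ the \emph{reduction} of $a$ at $x$. Reduction is an incidence-preserving map onto the link of $x$, which is a projective plane of order $q$.

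The model apartment has vertex set $\Lambda=\ZZ^3/\ZZ(1,1,1)$. The images $e_1,e_2,e_3$ of the basis vectors have sum zero, and the neighbours of $v$ are the $v\pm e_i$. Whenever $i,j,k$ occur together as indices, they are $1,2,3$ in some order. The half-apartments are the translates of the sets
\[
D_{ij}=\{v\mid v_i\ge v_j\}.
\]
The \emph{hull} of a subset of $\Lambda$ is the intersection of the half-apartments containing it. For instance the hexagon $B_r=\{v\mid |v_i-v_j|\le r \text{ for all } i,j\}$ is the hull of $re_1,re_2,re_3$.

A \emph{flat} is a simplicial isometric embedding $\phi$ of the model apartment in $X$ such that each ray $\phi(\NN e_i)$ ends at a point $p_i=p_i(\phi)$. The ray $\phi(-\NN e_i)$ then ends at the line $L_i=p_jp_k$. The \emph{antiflag of $\phi$} is $(p_3,L_3)$. The space $\FF$ of flats is the disjoint union of the compact open sets $\FF_x=\{\phi\mid\phi(0)=x\}$. The action of $\Gamma$ on $\FF$ is proper and cocompact. It commutes with the action of $\Lambda$ given by $(\tau_v\phi)(v')=\phi(v'+v)$.

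We use the following standard facts; see \cite[Chapter 11]{AB} and \cite{Parreau}, and \cite{BCL} for wall trees.
\begin{itemize}
\item[(B1)] Two flats which agree on a set agree on its hull.
\item[(B2)] Every triple of non-collinear points is the triple $(p_1,p_2,p_3)$ of a flat. The flats of $\FF_x$ correspond bijectively to the triples whose reductions at $x$ are not collinear.
\item[(B3)] For an antiflag $(p,L)$, the union $W(p,L)$ of the apartments having $p$ and $L$ at infinity is isometric to $T\times\RR$. Here $T$ is a $(q+1)$-regular tree whose ends are the points of $L$. A vertex $x$ lies in $W(p,L)$ if and only if $\bar p\notin\bar L$. In that case, for $\eta\in L$, the rays $[x,\eta)$ and $[x,\eta p)$ lie in $W(p,L)$, and both project edge by edge onto a ray of $T$ ending at $\eta$.
\end{itemize}
Exchanging points with lines, and $\phi$ with $v\mapsto\phi(-v)$, turns each statement into a \emph{dual} one.

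Let $\xi\in L$ and fix $x$. By (B3), $\eta[n]$ takes $q^n$ values on the set $\{\eta\in L\mid\bar\eta\ne\bar\xi\}$. Let $\nu_{L,\xi}$ be the probability measure on this set for which these values are equally likely, for every $n$.

\begin{lemma}\label{lem:levels}
Fix a vertex $x$ and $n\geq1$.
\begin{enumerate}
\item If two points $a,b$ have distinct reductions, then $(ab)[n]$ depends only on $a[n]$ and $b[n]$. The dual statement holds for the intersection of two lines.
\item Let $L,M$ be lines through a point $\xi$, and let $b$ be a point with $\bar b\notin\bar L$ and $\bar b\notin\bar M$. Then the perspectivity $\eta\mapsto\eta b\cap M$ sends $\nu_{L,\xi}$ to $\nu_{M,\xi}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (B2) there is a flat $\phi\in\FF_x$ with $p_1=a$ and $p_2=b$. Then $(ab)[n]=\phi(ne_1+ne_2)$. Since $ne_1+ne_2$ is in the hull of $ne_1$ and $ne_2$, the first claim follows from (B1).

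For the second, $\bar\eta\ne\bar b$ and $\overline{\eta b}\neq\bar M$. Hence $(\eta b\cap M)[n]$ depends only on $\eta[n]$. The inverse perspectivity has the same property, and both fix $\xi$.
\end{proof}

\subsection{Moving one vertex of the triangle}

The half-apartment $D_{ij}$ is the hull of the rays $\NN e_i$, $\NN e_k$ and $-\NN e_k$. So knowing $\phi|_{D_{ij}}$ is the same as knowing $x=\phi(0)$, $p_i$, $p_k$ and $L_k$. The flats which agree with $\phi$ on $D_{ij}$ are obtained by replacing $p_j$ with a point $\eta\in L_k$ such that $\bar\eta\ne\bar p_i$. Let $\lambda^{ij}_\phi$ be the probability measure on these flats for which $\eta$ has law $\nu_{L_k,p_i}$. The measure $\lambda_\phi$ of the introduction is $\lambda^{12}_\phi$.

The hull of $D_{ij}$ and $ne_j$ is $D_{ij}+ne_j$. Hence $\lambda_\phi^{ij}$ gives mass $q^{-n}$ to each of the $q^n$ extensions of $\phi|_{D_{ij}}$ to this larger half-apartment. This description does not refer to the origin, and it gives the following.
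\begin{itemize}
\item[($*$)] Let $v_i\le v_j$, so that $D_{ij}\subset D_{ij}+v$. If $\psi$ has law $\lambda^{ij}_\phi$, then the law of $\tau_v\psi$, given its restriction to $D_{ij}$, is $\lambda^{ij}_{\tau_v\psi}$.
\end{itemize}

An \emph{$r$-cylinder} is the set of flats having a prescribed restriction to $B_r$. It is determined by the three vertices $p_i[r]$.

\begin{lemma}\label{lem:cyl}
For $r\ge1$, the flats which agree with $\phi$ on $B_r\cap D_{ij}$ form $q^r$ $r$-cylinders, each of $\lambda^{ij}_\phi$-measure $q^{-r}$.
\end{lemma}

\begin{proof}
The values of $\eta[r]$ give $q^r$ such cylinders. Conversely, let $\psi$ agree with $\phi$ on $B_r\cap D_{ij}$, a set which contains $re_i$ and $\pm re_k$. Put $\eta=L_k(\phi)\cap L_i(\psi)$. As $L_k(\phi)[r]=L_k(\psi)[r]$, Lemma \ref{lem:levels} gives $\eta[r]=p_j(\psi)[r]$. So replacing $p_j(\phi)$ with $\eta$ gives a flat in the cylinder of $\psi$.
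\end{proof}

\subsection{Measures}

A finite measure $\mu$ on $\Gamma\backslash\FF$ corresponds to a $\Gamma$-invariant Radon measure $\tilde\mu$ on $\FF$. For a $\Gamma$-invariant function $f$ we have
\begin{equation}\label{eq:lift}
\mu(f)=\sum_{x\in\Gamma\backslash X^0}\frac1{|\Gamma_x|}\int_{\FF_x}f\,d\tilde\mu .
\end{equation}
This correspondence commutes with the maps $\tau_v$. Conditional laws always refer to $\tilde\mu$. They are well defined, since we always condition on the value of the flat at one vertex at least.

Put $A_{ij}f(\phi)=\lambda^{ij}_\phi(f)$. By Lemma \ref{lem:cyl}, the operator $A_{ij}$ preserves the space of locally constant functions on $\Gamma\backslash\FF$.

\begin{definition}
The measure $\mu$ is \emph{$(i,j)$-uniform} if $\mu(A_{ij}f)=\mu(f)$ for all locally constant $f$. Equivalently, the law of $\phi$ given $\phi|_{D_{ij}}$ is $\lambda^{ij}_\phi$ almost surely. It is \emph{horocyclic} if it is $(1,2)$-uniform.
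\end{definition}

These conditions pass to weak-* limits.

\begin{example}
For the building of $G=\PGL_3(K)$ we have $\FF=G/A^0$, where $A^0$ is the maximal compact subgroup of $A$, and $\Lambda=A/A^0$. A $\Lambda$-invariant measure is $(i,j)$-uniform when its lift to $\Gamma\backslash G$ is invariant under the root group of the entry $(i,j)$.
\end{example}

The \emph{prouniform measure} $\mu_0$ of \cite{BFL} is the probability measure such that the $\tilde\mu_0$-measure of an $r$-cylinder depends only on $r$. It has full support.

\begin{lemma}\label{lem:uniform}
Let $\mu$ be a probability measure on $\Gamma\backslash\FF$.
\begin{enumerate}
\item Suppose that $\mu$ is $(1,2)$-uniform and $(2,1)$-uniform. Given $\phi(0)$ and the antiflag of $\phi$, all possible values of $(p_1[r],p_2[r])$ are equally likely.
\item If $\mu$ is $\Lambda$-invariant and $(i,j)$-uniform for all $i\neq j$, then $\mu=\mu_0$.
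\end{enumerate}
\end{lemma}

\begin{proof}
In the first case, the conditional probability of a value does not change when one of $p_1,p_2$ is moved along $L_3$, keeping the reductions distinct. Since $\bar L_3$ has at least three points, such moves connect all the possible pairs.

In the second case, Lemma \ref{lem:cyl} shows that the measure of the $r$-cylinder of $\phi\in\FF_x$ does not change when $p_j$ is moved along $p_ip_j$ within $\FF_x$. Two such moves replace $p_k$ with any point $p_k'$ whose reduction is off $\bar L_k$: one passes through $p_ip_k\cap p_jp_k'$. A projective plane is not the union of two lines, so these replacements connect any two flats of $\FF_x$. Thus all $r$-cylinders in $\FF_x$ have the same measure.

Now let $y$ be a point of the link of $x$. The set $\{\phi\mid\phi(0)=x,\ \phi(e_1)=y\}$ has measure $\tilde\mu(\FF_x)/(q^2+q+1)$. Translating by $e_1$, its measure is also $\tilde\mu(\FF_y)/(q^2+q+1)$. Hence $\tilde\mu(\FF_x)$ does not depend on $x$.
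\end{proof}

Let $\OO$ be a $\Gamma$-orbit of antiflags, and let $\FF_\OO$ be the set of flats whose antiflag is in $\OO$. Consider the pairs formed by a member of $\OO$ and a vertex of its wall tree. The orbit $\OO$ is periodic if and only if $\Gamma$ has finitely many orbits on these pairs. This holds if and only if each vertex lies in the wall trees of only finitely many members of $\OO$.

When $\OO$ is periodic, $\FF_\OO$ is therefore a closed proper subset of $\FF$. We define the probability measure $\mu_\OO$ by giving the same mass to each of the above pairs, and distributing $(p_1,p_2)$ as in Lemma \ref{lem:uniform}(1). The support of $\tilde\mu_\OO$ is $\FF_\OO$.

There are only countably many periodic antiflags. Indeed, if $(p,L)$ is periodic and $x\in W(p,L)$, then two vertices of $[x,p)$ are equivalent under the stabilizer of $(p,L)$. So some element of $\Gamma$ translates a geodesic line from $L$ to $p$ towards $p$, and this element determines $(p,L)$.

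\section{Entropy of the roots}\label{sec:entropy}

In this section $\mu$ is a $\Lambda$-invariant probability measure on $\Gamma\backslash\FF$.

\subsection{Conditional entropy}

Let $P\subset\Lambda$ be non-empty and $Q\subset\Lambda$ be finite. The conditional probability of $\phi|_Q$ given $\phi|_P$ is a $\Gamma$-invariant function of $\phi$. Let $H(Q\mid P)$ be the $\mu$-integral of minus its logarithm. This number does not change when $P$ and $Q$ are translated together.

When $0\in P$, formula \eqref{eq:lift} expresses $H(Q\mid P)$ as a weighted sum of ordinary conditional entropies on the spaces $\FF_x$. It therefore has the usual properties:
\begin{itemize}
\item it satisfies the chain rule;
\item it decreases when $P$ grows, with equality exactly in the case of conditional independence;
\item it is continuous along increasing unions of sets $P$.
\end{itemize}
Moreover, by (B1), it depends only on the hulls of $P$ and of $P\cup Q$.

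For a finite non-empty set $P$ we also put
\[
H(P)=-\int\log\tilde\mu\{\psi\mid\psi|_P=\phi|_P\}\,d\mu(\phi).
\]
This number is finite and invariant under translations, and $H(P\cup Q)=H(P)+H(Q\mid P)$.

Define
\[
h_{ij}=H(e_j\mid D_{ij})\in[0,\log q].
\]
The chain rule gives $H(ne_j\mid D_{ij})=nh_{ij}$. Hence $\mu$ is $(i,j)$-uniform if and only if $h_{ij}=\log q$.

Let $C_k=D_{ik}\cap D_{jk}$. It is the hull of $\NN e_i$ and $\NN e_j$, so knowing $\phi|_{C_k}$ is the same as knowing $\phi(0)$, $p_i$ and $p_j$.

\begin{lemma}\label{lem:product}
Given $\phi|_{C_k}$, the lines $L_i$ and $L_j$ are independent. Moreover,
\[
H(-e_i\mid C_k)=h_{ik},\qquad H(e_k\mid C_k)=h_{ik}+h_{jk},\qquad H(-e_k\mid -C_k)=h_{ki}+h_{kj}.
\]
\end{lemma}

\begin{proof}
Write $C=C_k$. For $m,n\geq0$, the hull of $C$ and $-me_j$ is $C-me_j$. Adding to this set either the vertex $-ne_i$ or the vertex $-ne_i-me_j$ produces the same hull, namely $C-ne_i-me_j$. Therefore
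\[
H(-ne_i\mid C\cup\{-me_j\})=H(-ne_i-me_j\mid C-me_j)=H(-ne_i\mid C),
\]
the last equality being translation invariance. So $L_i[n]=\phi(-ne_i)$ and $L_j[m]=\phi(-me_j)$ are independent given $\phi|_C$, for all $m$ and $n$.

The sets $C-me_j$ increase to $D_{ik}$. Letting $m\to\infty$ we get $H(-e_i\mid C)=H(-e_i\mid D_{ik})=h_{ik}$. The hull of $C$ and $e_k$ is also the hull of $C$, $-e_i$ and $-e_j$, so the second formula follows from independence. The third is dual to the second.
\end{proof}

\begin{lemma}\label{lem:balance}
We have $h_{ik}+h_{jk}=h_{ki}+h_{kj}$. If $h_k$ denotes this common value, then
\[
\limsup_{n\to\infty}\frac1n H(\{0,e_k,\dots,ne_k\})\le h_k .
\]
\end{lemma}

\begin{proof}
Since $H(B_r)=H(B_r+e_k)$, we have $H(B_r+e_k\mid B_r)=H(B_r\mid B_r+e_k)$. The hull of the two hexagons is the hull of $B_r$ and $(r+1)e_k$. It is also the hull of $B_r+e_k$ and $-re_k$. After translating, we obtain
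\[
H(B_r+e_k\mid B_r)=H(e_k\mid B_r-re_k)=H(-e_k\mid B_r+re_k).
\]
As $r\to\infty$, the sets $B_r-re_k$ increase to $C_k$ and the sets $B_r+re_k$ increase to $-C_k$. Lemma \ref{lem:product} now gives the equality.

By the chain rule, $H(\{0,e_k,\dots,ne_k\})\le H(B_r)+nH(B_r+e_k\mid B_r)$ for every $r$. Divide by $n$, let $n\to\infty$, and then let $r\to\infty$.
\end{proof}

\subsection{Perspectivities}

The next proposition replaces the relation $[U_{ij},U_{jk}]=U_{ik}$ between root groups.

\begin{proposition}\label{prop:commutator}
Assume that $\mu$ is ergodic. If $h_{ij}=\log q$ and $h_{jk}>0$, then $h_{ik}=\log q$.
\end{proposition}

\begin{proof}
We may take $(i,j,k)=(1,2,3)$. Condition on $x=\phi(0)$, $\xi=p_1$ and $L=L_3$. The flat is then determined by $\eta=p_2$ and $p=p_3$. Since $\mu$ is $(1,2)$-uniform, the law of $\eta$ given $p$ is $\nu=\nu_{L,\xi}$, which does not depend on $p$. So the conditional law of $(\eta,p)$ is a product $\nu\otimes\theta$. In particular $\theta$ is also the law of $p$ given $\phi|_{C_3}$.

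Disintegrate $\theta$ along the map $p\mapsto\xi p$, writing $\theta=\int\theta_M\,d\alpha(M)$, where $M$ runs over the lines through $\xi$. The restriction $\phi|_{D_{13}}$ is given by $x$, $\xi$, $\eta$ and $L_2=\xi p$. So $\theta_M$, with $M=L_2$, is the law of $p$ given $\phi|_{D_{13}}$.

By Lemma \ref{lem:product}, for $\nu$-almost every $\eta$, the lines $\xi p$ and $\eta p$ are independent under $\theta$. That is, for almost every $M$, the law of $\eta p$ under $\theta_M$ is equal to its law under $\theta$. Hence, for almost every $(M,M',\eta)$, the measure $\theta_M$ is the image of $\theta_{M'}$ under $b\mapsto\eta b\cap M$. Averaging over $\eta$, we find for almost every $(M,M')$ that
\[
\theta_M=\int\left(\int\delta_{\eta b\cap M}\,d\nu(\eta)\right)d\theta_{M'}(b).
\]
Suppose that $\bar M'\ne\bar M$. For $\theta_{M'}$-almost every $b$ we have $\bar b\in\bar M'$ and $\bar b\notin\bar L$. So $\bar b\ne\bar\xi$, and therefore $\bar b\notin\bar M$. By Lemma \ref{lem:levels}(2) the inner integral is $\nu_{M,\xi}$. We conclude that if $\bar M$ is not $\alpha$-almost surely constant, then $\theta_M=\nu_{M,\xi}$ for almost every $M$.

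Now $\bar M=\phi(-e_2)$, and $H(-e_2\mid C_3)=h_{23}>0$ by Lemma \ref{lem:product}. So $\bar M$ is not constant for a set of $(x,\xi,L)$ of positive measure. Let $E\subset\Gamma\backslash\FF$ be the set of flats $\phi$ at which the conditional law given $\phi|_{D_{13}}$ is $\lambda^{13}_\phi$. We have shown that $\mu(E)>0$.

By ($*$), we have $\tau_vE\subset E$ up to a null set whenever $v_1\le v_3$. These maps preserve the finite measure $\mu$ and generate $\Lambda$, so $E$ is invariant. By ergodicity $\mu(E)=1$.
\end{proof}

\begin{corollary}\label{cor:dichotomy}
Assume that $\mu$ is ergodic and horocyclic. Then either $\mu=\mu_0$, or $\mu$ is $(2,1)$-uniform and $h_3=0$.
\end{corollary}

\begin{proof}
We have $h_{12}=\log q$, and Lemma \ref{lem:balance} gives
\[
h_{21}+h_{31}=h_{12}+h_{13},\qquad h_{21}+h_{23}=h_{12}+h_{32}.
\]

Suppose first that $h_{23}>0$. Proposition \ref{prop:commutator} gives $h_{13}=\log q$, and the first equation then forces $h_{21}=h_{31}=\log q$. The proposition, applied to $(2,1,3)$, gives $h_{23}=\log q$. The second equation gives $h_{32}=\log q$. So $\mu=\mu_0$ by Lemma \ref{lem:uniform}(2).

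Suppose now that $h_{23}=0$. The second equation forces $h_{21}=\log q$. If $h_{13}$ were positive, the proposition would give $h_{23}=\log q$. So $h_3=h_{13}+h_{23}=0$.
\end{proof}

\section{Pairs of wall trees}\label{sec:pairs}

\subsection{Floor and ceiling}

Let $y$ be a vertex of $W=W(p,L)=T\times\RR$, and take reductions at $y$. The $q+1$ points of $\bar L$ are the \emph{lower neighbours} of $y$ in $W$. The $q+1$ lines through $\bar p$ are its \emph{upper neighbours}. There is one neighbour of each kind over each edge of $T$ issuing from the projection of $y$. A move to a lower (resp. upper) neighbour is a \emph{descending} (resp. \emph{ascending}) step.

In a flat with antiflag $(p,L)$, the steps $e_1$ and $e_2$ descend, towards the ends $p_1$ and $p_2$ of $T$ respectively. The steps $-e_2$ and $-e_1$ ascend, towards $p_1$ and $p_2$ respectively. In particular the reverse of a descending step is an ascending step, and steps connect all the vertices of $W$.

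Let $(p',L')$ be a second antiflag. Let $u(y)$ be the length of $[y,p)\cap[y,p')$, and let $w(y)$ be the length of $[y,L)\cap[y,L')$. These lengths are infinite only when $p'=p$, respectively $L'=L$. The \emph{closeness} of the two antiflags at $y$ is
\[
c(y)=\min(u(y),w(y)).
\]
If $c(y)\ge1$, then $y\in W(p',L')$. The functions $u$ and $w$ measure the distance to the ceiling and to the floor of the intersection of the two wall trees. The next lemma is a local form of the description of convex subsets of wall trees in \cite[\S3.1]{BFL}.

\begin{lemma}\label{lem:ceiling}
Consider a step in $W$ from $y$ to $y'$.
\begin{enumerate}
\item Assume that $p'\neq p$ and $u(y)\ge1$, and put $\zeta=pp'\cap L$. Then
\[
u(y')-u(y)=\mathbf 1[\text{the step points towards }\zeta]-\mathbf 1[\text{the step ascends}].
\]
\item Assume that $L'\ne L$ and $w(y)\ge1$, and put $\zeta'=L\cap L'$. Then
\[
w(y')-w(y)=\mathbf 1[\text{the step points towards }\zeta']-\mathbf 1[\text{the step descends}].
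\]
\end{enumerate}
\end{lemma}

\begin{proof}
The two statements are dual, so we prove the first. Choose $\eta\in L$ with $\bar\eta\ne\bar\zeta$ at $y$, in such a way that the step points towards $\zeta$ or towards $\eta$. Since $\bar p'=\bar p$, the triples $(\zeta,\eta,p)$ and $(\zeta,\eta,p')$ define flats $\phi,\phi'\in\FF_y$.

As $p'$ lies on $\zeta p$, these two flats agree on $D_{13}$. They are distinct, so by (B1) the set on which they agree is $\{v\mid v_1-v_3\ge-a\}$ for some integer $a\geq 0$. For $v$ in this set, the rays from $\phi(v)$ to $p$ and to $p'$ are $\phi(v+\NN e_3)$ and $\phi'(v+\NN e_3)$. Hence
\[
u(\phi(v))=a+v_1-v_3 .
\]
In particular $a=u(y)\ge1$. It remains to evaluate this formula at $v=e_1,e_2,-e_2,-e_1$.
\end{proof}

\subsection{Measures without transverse entropy}

\begin{proposition}\label{prop:periodic}
Let $\mu$ be an ergodic $\Lambda$-invariant probability measure which is $(1,2)$-uniform and $(2,1)$-uniform. If $h_3=0$, then $\mu=\mu_\OO$ for some periodic orbit $\OO$.
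\end{proposition}

\begin{proof}
For a vertex $x$, let $m_x$ be the image of $\tilde\mu|_{\FF_x}$ under the map sending a flat to its antiflag. Let $E$ be a Borel set of antiflags whose wall trees all contain $x$ and have a given vertex $y$ as a lower neighbour of $x$. By Lemma \ref{lem:uniform}(1) and invariance under $\tau_{e_2}$,
\begin{equation}\label{eq:compat}
\frac{m_x(E)}{q+1}=\tilde\mu\{\phi\mid\phi(0)=x,\ \phi(e_2)=y,\ (p_3,L_3)\in E\}=\frac{m_y(E)}{q+1}.
\end{equation}

Assume first that some $m_x$ has an atom, and let $\OO$ be the orbit of this antiflag. By \eqref{eq:compat} and $\Gamma$-invariance, every member of $\OO$ is an atom of the same mass for $m_y$, at every vertex $y$ of its wall tree. The measures $m_y$ are finite, so $\OO$ is periodic. The invariant set $\FF_\OO$ has positive measure, hence full measure. Lemma \ref{lem:uniform}(1) then shows that $\mu=\mu_\OO$.

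Assume now that no $m_x$ has an atom. We will show that $h_3>0$, a contradiction. Regard $u(x)$ and $w(x)$ as functions of a pair of antiflags, and for $n\geq1$ put
\[
\Pi(n)=\sum_{x\in\Gamma\backslash X^0}\frac1{|\Gamma_x|}\,(m_x\otimes m_x)\{u(x)=n\}.
\]
We claim that $q\,\Pi(n)\le\Pi(n-1)$ for $n\ge2$.

Take a pair of antiflags whose wall trees contain $x$, with $u(x)=n$. The upper neighbours of $x$ are the same in both wall trees, because $\bar p=\bar p'$. In the first wall tree, exactly $q$ of them are reached by a step which does not point towards $\zeta$. Call them the \emph{successors} of $x$ for this pair. A successor $y$ has $u(y)=n-1$ by Lemma \ref{lem:ceiling}. Moreover $x$ is determined by $y$ and the pair, since it is the lower neighbour of $y$ in the direction of $\zeta$.

Let $F(x,y)$ be the $(m_x\otimes m_x)$-measure of the set of pairs for which $u(x)=n$ and $y$ is a successor of $x$. By \eqref{eq:compat}, this is also the $(m_y\otimes m_y)$-measure of that set. Hence
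\[
\sum_yF(x,y)=q\,(m_x\otimes m_x)\{u(x)=n\},\qquad \sum_xF(x,y)\le(m_y\otimes m_y)\{u(y)=n-1\}.
\]
The function $F$ is $\Gamma$-invariant. Summing over the orbits of pairs of vertices in two ways gives
\[
\sum_{x\in\Gamma\backslash X^0}\frac1{|\Gamma_x|}\sum_yF(x,y)=\sum_{y\in\Gamma\backslash X^0}\frac1{|\Gamma_y|}\sum_xF(x,y),
\]
and the claim follows.

Thus the pairs with $n\le u<\infty$ have total mass $O(q^{-n})$. By duality, so do the pairs with $n\le w<\infty$. The pairs with $u=w=\infty$ form the diagonal, which is null since there are no atoms. With $P_n=\{-ne_3,\dots,ne_3\}$, we get
\[
\int\tilde\mu\{\psi\mid\psi|_{P_n}=\phi|_{P_n}\}\,d\mu(\phi)=\sum_{x\in\Gamma\backslash X^0}\frac1{|\Gamma_x|}(m_x\otimes m_x)\{c(x)\ge n\}=O(q^{-n}).
\]
By Jensen's inequality $H(P_n)\ge n\log q-O(1)$. Lemma \ref{lem:balance} then gives $h_3\ge\frac12\log q$.
\end{proof}

\subsection{Staying away from a periodic orbit}

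Fix a periodic orbit $\OO$. Let $\mathscr U_n$ be the set of flats $\psi$ whose antiflag has closeness at least $n$, at $\psi(0)$, with some member of $\OO$. This condition depends only on $\psi|_{P_n}$, where $P_n=\{-ne_3,\dots,ne_3\}$. So $\mathscr U_n$ is open, closed and $\Gamma$-invariant, and it contains $\FF_\OO$.

Only finitely many members of $\OO$ have a wall tree through a given vertex, and $\Gamma$ is cocompact. We can therefore choose $n_0\ge1$, depending only on $\OO$, such that two distinct members of $\OO$ have closeness less than $n_0$ at every vertex common to their wall trees.

\begin{proposition}\label{prop:away}
If the antiflag of $\phi$ is not in $\OO$, then for every $n>n_0$ we have
\[
\limsup_{N\to\infty}\mu_{\phi,N}(\mathscr U_n)\le4q^{n_0-n}.
\]
\end{proposition}

\begin{proof}
Let $(p,L)$ be the antiflag of $\phi$, and $W=W(p,L)$. At a given vertex of $W$, at most one member of $\OO$ has closeness at least $n_0$ with $(p,L)$. Let $c_0<\infty$ be the largest closeness at $\phi(0)$ between $(p,L)$ and a member of $\OO$.

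Fix $s,t\geq0$, and put $v=se_2-te_1$, $\ell=s+t$ and $m=\min(s,t)$. Choose a path $0=v^0,\dots,v^\ell=v$ in $\Lambda$ with steps $e_2$ and $-e_1$, whose last $2m$ steps alternate. For $\psi$ of law $\lambda_\phi$, put $y_a=\psi(v^a)$. This is a path in $W$ whose projection to $T$ follows the ray towards $p_2(\psi)$. So the projection is a non-backtracking random walk: given the past, each edge is chosen uniformly among $q$ possibilities. Among the steps after time $a$, at least
\[
r_a=\min\left(m,\left\lfloor\frac{\ell-a}2\right\rfloor\right)
\]
ascend, and at least $r_a$ descend.

Suppose that $\tau_v\psi\in\mathscr U_n$. Let $(p',L')$ be the member of $\OO$ with $c(y_\ell)\ge n$. Let $a$ be the smallest index such that $c(y_b)\ge n_0$ for all $b\geq a$. If $a=0$, then $c(y_a)\le c_0$. If $a>0$, then $c(y_a)=n_0$, since by Lemma \ref{lem:ceiling} the closeness changes by at most one along a step from $y_a$. In both cases $(p',L')$ is determined by $y_a$.

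Assume that $u(y_a)=c(y_a)$. Since $u(y_\ell)\ge n$, Lemma \ref{lem:ceiling} shows that at least $n-c(y_a)+r_a$ of the steps after time $a$ point towards $\zeta$. In a tree, a non-backtracking path which has moved away from an end never moves towards it again. So the \emph{first} $n-c(y_a)+r_a$ steps after time $a$ point towards $\zeta$. If instead $u(y_a)>c(y_a)$, then $w(y_a)=c(y_a)$, and the same conclusion holds with $\zeta'$ in place of $\zeta$.

The relevant end, $\zeta$ or $\zeta'$, is determined by $y_a$. Given $y_0,\dots,y_a$, the probability that the next $g$ steps all point towards a prescribed end is at most $q^{-g}$. Summing over $a$, and using $\sum_{b\ge0}q^{-\lfloor b/2\rfloor}\le4$, we obtain
\[
\lambda_\phi\{\psi\mid\tau_v\psi\in\mathscr U_n\}\le q^{c_0-n-m}+\sum_{a=1}^{\ell}q^{n_0-n-r_a}\le q^{c_0-n-m}+q^{n_0-n}\left(4+\ell q^{-m}\right).
\]
Among the pairs $0\le s,t<N$, the proportion with $m<\sqrt N$ tends to zero. For the other pairs, the right-hand side is at most $4q^{n_0-n}+o(1)$, uniformly as $N\to\infty$.
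\end{proof}

\section{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:measures}]
Let $\mu$ be $\Lambda$-invariant and horocyclic. We first check that almost all of its ergodic components are horocyclic.

Let $f$ be a bounded $\Lambda$-invariant function on $\Gamma\backslash\FF$. It is a limit in $L^1(\mu)$ of functions $f_r$ depending only on $\phi|_{B_r}$. By invariance it is also the limit of the functions $f_r\circ\tau_{re_1}$, which depend only on $\phi|_{D_{12}}$. So $f$ is measurable with respect to $\phi|_{D_{12}}$, up to a null set. The operator $A_{12}$ is the corresponding conditional expectation, so $\mu(f\cdot(A_{12}g-g))=0$ for every locally constant $g$. This holds for all invariant $f$, so $A_{12}g-g$ has integral zero for almost every ergodic component. Letting $g$ run over a countable spanning set proves the assertion.

By Corollary \ref{cor:dichotomy} and Proposition \ref{prop:periodic}, almost every component is therefore $\mu_0$ or one of the countably many measures $\mu_\OO$.
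\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Let $\mu$ be a weak-* limit of a subsequence of $(\mu_{\phi,N})$. It is invariant under $\tau_{e_2}$ and $\tau_{-e_1}$, hence under $\Lambda$. Each $\mu_{\phi,N}$ is horocyclic by ($*$), hence so is $\mu$. By Theorem \ref{thm:measures},
\[
\mu=b_0\mu_0+\sum_\OO b_\OO\mu_\OO .
\]
Let $\OO$ be a periodic orbit which does not contain the antiflag of $\phi$. Proposition \ref{prop:away} gives $b_\OO\le\mu(\mathscr U_n)\le4q^{n_0-n}$ for all $n>n_0$, so $b_\OO=0$. If the antiflag of $\phi$ is not periodic, it follows that $\mu=\mu_0$.

If the antiflag of $\phi$ lies in a periodic orbit $\OO'$, then $\tilde\mu$ is carried by the closed proper subset $\FF_{\OO'}$. Since $\mu_0$ has full support we get $b_0=0$, and so $\mu=\mu_{\OO'}$. This proves the first part.

In particular each $\mu_{\OO'}$ is $\Lambda$-invariant and horocyclic. Moreover, for every periodic orbit $\OO\neq\OO'$, Proposition \ref{prop:away} gives $\mu_{\OO'}(\mathscr U_n)\le4q^{n_0-n}$, where $\mathscr U_n$ and $n_0$ depend only on $\OO$.

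Now let $\mu$ be a limit of a subsequence of $(\mu_{\OO_r})$. It is $\Lambda$-invariant and horocyclic. Any given $\OO$ differs from $\OO_r$ for $r$ large, so $\mu(\mathscr U_n)\le4q^{n_0-n}$ for all $n>n_0$. As before, all the coefficients $b_\OO$ vanish and $\mu=\mu_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $\FF\to\TT$ given by $\phi\mapsto(p_1,L_3,p_3)$ is continuous, surjective and $\Gamma$-equivariant. Let $\FF_Y$ be the preimage of $Y$. It is a closed proper subset of $\FF$, invariant under $\Gamma$ and $\Lambda$. The map does not involve $p_2$, so $\FF_Y$ contains the support of $\lambda_\phi$ for every $\phi\in\FF_Y$. Its image in $\Gamma\backslash\FF$ therefore carries the measures $\mu_{\phi,N}$ and their limits. It cannot carry $\mu_0$, which has full support.

By Theorem \ref{thm:equi}(1), the antiflag of every $\phi\in\FF_Y$ lies in a periodic orbit $\OO$, and $\FF_Y$ contains the support $\FF_\OO$ of $\tilde\mu_\OO$. By Theorem \ref{thm:equi}(2), only finitely many orbits $\OO$ occur. This is the required description of $Y$.

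Finally, let $Z$ be the closure of the orbit of an antiflag. If $Z$ is not the whole space of antiflags, we apply the above to the set of all triples lying over $Z$, and we find that the antiflag is periodic.
\end{proof}

\section*{List of notations}

\begin{tabular}{ll}
$a[n]$, $\bar a$ & $n$-th vertex and first vertex on the ray from the base vertex to $a$\\
$D_{ij}$, $C_k$, $B_r$ & half-apartments, cones and hexagons in $\Lambda$\\
$\FF$, $\FF_x$, $\FF_\OO$ & all flats, flats based at $x$, flats with antiflag in $\OO$\\
$p_i$, $L_i$ & vertices and sides of the triangle at infinity of a flat\\
$\nu_{L,\xi}$, $\lambda^{ij}_\phi$ & uniform measures on a line and on the extensions of $\phi|_{D_{ij}}$\\
$\mu_0$, $\mu_\OO$ & prouniform measure, measure of a periodic orbit\\
$h_{ij}$, $h_k$ & entropy of a root, entropy in the direction $e_k$\\
$u$, $w$, $c$ & distance to the ceiling, distance to the floor, closeness
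\end{tabular}

\end{document}
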